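\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}
\setlist[enumerate]{label={\rm(\alph*)}}

\def\fS{\mathfrak S}
\def\cS{\mathscr S}
\def\rS{\overline{\mathscr S}}
\def\cU{\mathscr U}
\def\cC{\mathcal C}
\def\cB{\mathcal B}
\def\bB{\mathbf B}
\def\bM{\mathbb M}
\def\bT{\mathbb T}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\SL{{\rm SL}_n}
\def\bk{\mathbf k}
\def\bg{\mathbf g}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Categorification of skein algebras of bordered surfaces]{Categorification of the stated and reduced stated ${\rm SL}_n$-skein algebras of bordered surfaces}
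\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Huang and Wang recently categorified the reduced stated $\SL$-skein algebra of a polygon. We treat all triangulable surfaces with non-empty boundary, of any genus and with any number of interior punctures. Both the stated and the reduced stated skein algebra are shown to be Grothendieck rings, over $\Z[\omega^{\pm1/2}]$, of graded abelian monoidal categories. When there are no interior punctures, the reduced quantum trace is injective. If there are also at least two punctures, the reduced algebra equals its quantum cluster algebra and upper cluster algebra, cluster monomials are classes of real simple objects, and the basis of simple objects is invariant under the mapping class group.

The main point is that, after boundary edges are added, the stated skein algebra becomes a quantum unipotent coordinate ring of Kac--Moody type in which some quantum determinants are set equal to $1$.
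\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An integer $n\ge2$ is fixed once and for all. Algebras are taken over $R=\Z[\omega^{\pm1/2}]$, with $\xi=\omega^n$ and $t=\omega^{n^2}$. We write $x\doteq y$ when $x$ and $y$ differ by a unit of $R$. Surfaces are connected and oriented.

\subsection{Background}

\subsubsection{Skein algebras and quantum cluster algebras}

L\^e and Sikora \cite{LS} defined the stated $\SL$-skein algebra $\cS(\fS)$ of a punctured bordered (pb) surface $\fS$, and L\^e and Yu \cite{LY} introduced its reduced quotient $\rS(\fS)$. Suppose that $\fS$ is triangulable and has no interior punctures. Then $\rS(\fS)$ maps to a quantum torus by the $A$-version quantum trace. L\^e and Yu conjectured that this map is injective, which is known for $n\le3$ and for polygons \cite{LY}.

Huang and Wang \cite{HW25} showed that the image lies in the quantum upper cluster algebra $\cU(\fS)$ of the Fock--Goncharov seed \cite{FG}. For surfaces with at least two punctures, they conjectured that it equals both $\cU(\fS)$ and the quantum cluster algebra $\mathscr A(\fS)$. This is known for $n=2$ \cite{Mul,LY22}, at $\omega^{1/2}=1$ \cite{IOS}, and for polygons \cite{CHW}. In the last case the theta basis \cite{DM} gives a positive basis.

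\subsubsection{Monoidal categorification}

Monoidal categorification of cluster algebras goes back to Hernandez and Leclerc \cite{HL}. For a polygon, the main theorem of \cite{HW26} identifies $\rS(\fS)$ with a cocycle twist of the ring of $(q,t)$-characters of a category built from modules over a quantum affine algebra. The proof matches the skein seed with the seed of a power of the Garside braid. Seeds of braid words have also been categorified with quiver Hecke algebras, by Qin \cite{Qin24} up to changes of coefficients and quantization, and by Bi \cite{Bi}.

Beyond polygons, the results we know concern $n=2$. Allegretti, Kim and Shan \cite{AKS} categorified Kauffman bracket skein algebras in genus zero. Qin and Shen \cite{QS} identified the band basis of \cite{Thu} with the common triangular basis, and suggested that there should be an underlying monoidal category.

\subsection{A categorification for arbitrary bordered surfaces}

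By a \emph{graded monoidal categorification} of an $R$-algebra we mean an isomorphism with the Grothendieck ring $K(\cC)$ of a category $\cC$ of the following kind. It is $\C$-linear, abelian and monoidal, its tensor product is exact, and its objects have finite length. The element $\omega^{1/2}$ acts by a grading shift, which permutes the simple objects freely.

\begin{maintheorem}\label{thmA}
Let $\fS$ be a triangulable pb surface with non-empty boundary. Then $\cS(\fS)$ and $\rS(\fS)$ have graded monoidal categorifications. The simple objects give reflection-invariant $R$-bases with structure constants in $\Z_{\ge0}[\xi^{\pm1/2}]$.
\end{maintheorem}

\begin{maintheorem}\label{thmB}
Suppose in addition that $\fS$ has no interior punctures.
\begin{enumerate}
\item The quantum trace of $\rS(\fS)$ is injective, over every ground ring.
\end{enumerate}
If $\fS$ has at least two punctures, then the following also hold.
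\begin{enumerate}[resume]
\item $\rS(\fS)=\mathscr A(\fS)=\cU(\fS)$.
\item The categorification of $\rS(\fS)$ can be chosen so that cluster monomials are classes of real simple objects, frozen variables are classes of invertible objects, and exchange relations come from short exact sequences.
\item The resulting basis does not depend on the choices made in the construction. It is invariant under the mapping class group.
\end{enumerate}
\end{maintheorem}

Thus the categorification and positivity statements of \cite{HW26} extend from polygons to bordered surfaces, and from the reduced algebra to the full stated algebra. The quantum algebra is now an ordinary Grothendieck ring, because the cocycle is absorbed in the grading of the tensor product. Parts (a) and (b) are the two conjectures recalled above. Part (d) concerns the basis only; we do not prove that the category is independent of the choices.

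\begin{maincorollary}\label{corC}
Let $\Sigma$ be a closed surface with at least one point removed and with $\chi(\Sigma)\le0$. Over $\C(\omega^{1/2})$, the $\SL$-skein algebra of $\Sigma$ has an $R$-form with a graded monoidal categorification. In particular it has a basis with structure constants in $\Z_{\ge0}[\xi^{\pm1/2}]$.
\end{maincorollary}

The proof has four steps.

First, we add boundary edges to $\fS$ until it has a system of arcs $\gamma_1,\dots,\gamma_r$ which meet each boundary edge in increasing order. The algebra $\cS(\fS)$ is recovered from the larger one by taking invariants.

Second, we form a Dynkin diagram with a chain of type $A_{n-1}$ for each boundary edge and a node for each arc. It contains a cycle whenever $\fS$ is not simply connected. For an explicit Weyl group element, the dual PBW generators satisfy the commutation relations of the stated arcs (Theorem~\ref{thm:pres}). This is the main new ingredient. Enlarging a Dynkin diagram in order to use quiver Hecke algebras is an idea of Qin \cite{Qin24}, who applied it to braid words.

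Third, we show that $\rS(\fS)$, which is defined as a quotient of $\cS(\fS)$, is also a localization of the subalgebra of highest weight vectors (Proposition~\ref{prop:clasp}). For $n=2$ this is the comparison with Muller's algebra in \cite{LY22}; see also \cite{IY} for $n=3$. The corresponding category is obtained by the methods of \cite{KKK,KKOP21}.

Fourth, we check that the variables of one triangulation are real simple. The results of Kang, Kashiwara, Kim and Oh \cite{KKKO18} then lift the classical theorem of \cite{IOS} to the quantum algebra and carry simplicity through all mutations.

\subsection{Organization of the paper}

Section~\ref{sec:pre} lists the facts we use about quiver Hecke algebras. Section~\ref{sec:skein} contains the first and third steps, and Section~\ref{sec:cat} the second step and the localization. The main results are proved in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:pre}

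\subsection{Quiver Hecke algebras}

Take a finite simple graph with vertex set $I$. Let $\mathsf Q=\bigoplus_{i\in I}\Z\alpha_i$ be the root lattice of its Kac--Moody algebra, with $(\alpha_i,\alpha_i)=2$. We consider finite-dimensional graded modules over the quiver Hecke algebras \cite{KL,Rou} attached to an orientation of the graph, over $\C$. A module over the algebra indexed by $\beta\in\mathsf Q_+$ has \emph{weight} $\beta$. We allow degrees in $\frac1{2n^2}\Z$ and write $t^aM$ for the shift by $a$, so the Grothendieck ring under convolution $\circ$ is an $R$-algebra.

Each simple module has a unique self-dual shift, and $(M\circ N)^*\cong t^{(\beta,\gamma)}N^*\circ M^*$ for modules of weights $\beta,\gamma$. A simple module $M$ is \emph{real} if $M\circ M$ is simple. Let $\Lambda(M,N)$ be the degree of the renormalized $R$-matrix $M\circ N\to N\circ M$, and put $2\mathfrak d(M,N)=\Lambda(M,N)+\Lambda(N,M)$.

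\begin{theorem}[{\cite{KKKO15}, \cite[\S\S3.2, 4.1, 4.2]{KKKO18}}]\label{thm:KKKO}
Let $M$ be real simple and let $N$ be simple.
\begin{enumerate}
\item We have $\mathfrak d(M,N)\in\Z_{\ge0}$. The following are equivalent: $\mathfrak d(M,N)=0$; $M\circ N$ is simple; $[M]$ and $[N]$ quasi-commute. In that case $[M][N]=t^{-\Lambda(M,N)}[N][M]$, and $M\circ N$ is real if $N$ is real. If $\mathfrak d(M,N)=1$, then $M\circ N$ has length two.
\item The head $M\nabla N$ and the socle $M\Delta N$ of $M\circ N$ are simple. Each occurs once as a composition factor and, for fixed $M$, determines $N$. Moreover
\[
\Lambda(M,S)<\Lambda(M,M\nabla N)=\Lambda(M,N),\qquad
\Lambda(S',M)<\Lambda(M\Delta N,M)=\Lambda(N,M)
\]
for every composition factor $S$ other than the head and $S'$ other than the socle.
\item Write the composition factors of $M\circ N$ as $t^aL$ with $L$ self-dual. The exponent of every factor other than the head exceeds that of the head by a positive integer.
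\end{enumerate}
\end{theorem}

For $M$ of weight $\beta$, put $E_iM=e(\alpha_i,\beta-\alpha_i)M$ and $E_i^*M=e(\beta-\alpha_i,\alpha_i)M$. For classes $x,y$, with $y$ of weight $\gamma$,
\begin{equation}\label{eq:Leibniz}
E_i^*(xy)=x\,E_i^*(y)+t^{-(\alpha_i,\gamma)}E_i^*(x)\,y .
\end{equation}
Let $\varepsilon_i(M)$ and $\varepsilon_i^*(M)$ be the largest powers of these functors which do not kill $M$. We use three facts from crystal theory \cite{KL,LV}. The kernel of $E_i^*$ is spanned by classes of simple modules. If $M$ is self-dual simple and $\varepsilon_i^*(M)=1$, then $E_i^*M$ is self-dual simple. Finally, for simple $M$ of weight $\beta$,
\begin{equation}\label{eq:jump}
\varepsilon_i(M)+\varepsilon_i^*(M)\ge(\alpha_i,\beta).
\end{equation}

\subsection{The category $\mathscr C_w$}

Let $w=s_{i_1}\cdots s_{i_N}$ be a reduced expression and put $\beta_u=s_{i_1}\cdots s_{i_{u-1}}\alpha_{i_u}$. Let $\mathscr C_w$ consist of the modules $M$ such that $e(\gamma,\gamma')M\neq0$ only if $\gamma$ lies in the cone spanned by the $\beta_u$. It is a monoidal Serre subcategory, stable under all $E_i^*$.

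\begin{theorem}[{\cite[\S4]{Kim}, \cite[\S11]{KKKO18}, \cite{KKOP18}}]\label{thm:PBW}
There are self-dual simple modules $S_u\in\mathscr C_w$ of weights $\beta_u$ with the following properties.
\begin{enumerate}
\item The monomials $[S_1]^{c_1}\cdots[S_N]^{c_N}$ form an $R$-basis of $K(\mathscr C_w)$. Up to a shift, every simple class is one such monomial plus a combination of lexicographically smaller ones.
\item For $u<u'$, the element $[S_{u'}][S_u]-t^{(\beta_u,\beta_{u'})}[S_u][S_{u'}]$ is a combination of monomials in the $[S_{u''}]$ with $u<u''<u'$.
\end{enumerate}
\end{theorem}

\section{Stated skein algebras and their highest weight vectors}\label{sec:skein}

\subsection{Stated and reduced stated skein algebras}\label{sub:skein}

A pb surface is a compact surface with finitely many punctures removed, including at least one on each boundary circle. The components of its boundary are its \emph{boundary edges}. We orient them so that the surface lies on the left. A pb surface with non-empty boundary is triangulable unless it is a monogon or a bigon.

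The algebra $\cS(\fS)$ is spanned by stated $n$-webs in the thickened surface, modulo the relations of \cite{LS}, in the conventions of \cite[\S3.1]{HW26}. In a product the first factor lies on top. The \emph{reflection} is the anti-involution which reverses heights and inverts $\omega^{1/2}$. Call a set of endpoints on one boundary edge \emph{aligned} if their heights are consecutive and decrease along the edge. We use the following relations.
\begin{enumerate}[label={\rm(R\arabic*)}]
\item An $n$-valent vertex can be pushed onto a boundary edge. The result is the sum, with unit coefficients, over all bijective assignments of the states $1,\dots,n$ to $n$ aligned endpoints.
\item A trivial arc with aligned endpoints and states $i,j$ equals a unit if $i+j=n+1$, and equals $0$ otherwise.
\item Let $\alpha,\beta$ be disjoint arcs which share exactly one boundary edge $c$. Suppose each has one end on $c$, these ends are oriented alike, and that of $\alpha$ comes first. With subscripts for the states on $c$,
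\[
\beta_j\alpha_i=t^{-1/n}\bigl(t^{\delta_{ij}}\alpha_i\beta_j+\delta_{j<i}(t-t^{-1})\alpha_j\beta_i\bigr).
\]
\end{enumerate}

Let $W$ be the free module with basis $v_1,\dots,v_n$. For $1\le h<n$ define
\begin{gather*}
\check R(v_j\otimes v_i)=t^{\delta_{ij}}v_i\otimes v_j+\delta_{j<i}(t-t^{-1})v_j\otimes v_i,\\
\partial_hv_i=\delta_{h,i}v_{i+1},\qquad \kappa_hv_i=t^{\delta_{h+1,i}-\delta_{h,i}}v_i .
\end{gather*}
Then $\check R$ commutes with $1\otimes\partial_h+\partial_h\otimes\kappa_h$. The quantum matrix algebra $\mathcal O_t(M_n)$ is generated by the $x_{ij}=v_i\otimes v_j$. Its relations are the image of $\check R_{13}-\check R_{24}$ on $W^{\otimes4}$. Put $\mathcal O=\mathcal O_t(M_n)/(\det-1)$, a free $R$-module.

The following three facts are from \cite{LS}.

\emph{Bigons.} The skein algebra of a bigon is $\mathcal O$, with $x_{ij}$ corresponding to a stated arc, in either fixed orientation.

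\emph{Saturated systems.} Suppose $\partial\fS\ne\emptyset$. A \emph{saturated system} is a family of disjoint oriented arcs between boundary edges, maximal subject to the condition that each complementary region contains exactly one puncture. It has $r=m-\chi(\fS)$ arcs, where $m$ is the number of boundary edges. Thickening the arcs to bigons, with heights decreasing along each boundary edge, gives an $R$-linear isomorphism
\begin{equation}\label{eq:sat}
\mathcal O^{\otimes r}\xrightarrow{\ \sim\ }\cS(\fS).
\end{equation}

\emph{Quantum group actions.} Cutting off a bigon along a boundary edge $c$ makes $\cS(\fS)$ a comodule algebra over $\mathcal O$, hence a module algebra over $U_t(\mathfrak{sl}_n)$. Its weights are the \emph{edge weights} at $c$. The raising Chevalley generators $\partial_{c,h}$, $1\le h<n$, send a stated web to a combination of webs in which the state of one endpoint on $c$ has increased by $1$. We write $\cS^+(\fS)$ for the joint kernel of all $\partial_{c,h}$. It is a subalgebra.

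Let $p$ be a boundary puncture. Let $c$ be the edge starting at $p$ and $c'$ the edge ending at $p$; they may coincide. A stated corner arc around $p$ is \emph{bad} if its state on $c$ is smaller than its state on $c'$, and \emph{diagonal} if the two states agree. The algebra $\rS(\fS)$ is the quotient of $\cS(\fS)$ by the ideal generated by the bad arcs. In it the following hold \cite[\S7]{LY}.
\begin{enumerate}[label={\rm(C\arabic*)}]
\item Let a diagram consist of a corner arc $C$ and a web $\alpha$ lying farther from the puncture. Whatever the heights, it is $0$ if $C$ is bad, and it is $\doteq C\alpha$ if $C$ is diagonal.
\item A diagonal corner arc is invertible. It commutes with each weight vector up to a power of $\xi$, whose exponent is additive in the edge weights.
\end{enumerate}
The reason behind both is that the correction terms of a height exchange lower the state of $C$ on $c$ or raise it on $c'$.

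\subsection{Clasped webs and the quantum cluster structure}\label{sub:cluster}

A \emph{bundle} is a family of parallel strands running from one $n$-valent vertex to aligned endpoints. A stated web is \emph{clasped} if its endpoints are partitioned into bundles, and each bundle of $k$ strands carries the states $n-k+1,\dots,n$. By (R1) and (R2), a web vanishes if one of its bundles has a repeated state. Hence clasped webs lie in $\cS^+(\fS)$.

The \emph{frozen webs} at a boundary puncture $p$ are the clasped webs with one source near $p$, a bundle of $k$ strands to $c$, and a bundle of $n-k$ strands to $c'$, where $0<k<n$. Up to units of $R$, the frozen webs and the diagonal corner arcs generate the same subgroup of $\rS(\fS)^\times$; see \cite{LY} and \cite[Theorem~1.2]{HW25}.

Now let $\fS$ be triangulable without interior punctures. Slide the ends of ideal arcs from each puncture onto the boundary edge ending there. A triangulation then becomes a maximal family of disjoint, non-trivial, pairwise non-isotopic arcs between boundary edges. A triangle becomes a hexagon with three sides on $\partial\fS$.

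Let $V$ be the set of Fock--Goncharov small vertices of the triangulation. Then
\begin{equation}\label{eq:V}
|V|=(m-\chi(\fS))(n^2-1)-m\tbinom n2 .
\end{equation}
If $v\in V$ has barycentric coordinates $(i_1,i_2,i_3)$, where $i_1+i_2+i_3=n$, let $g_v$ be the clasped web in its hexagon with one source and bundles of $i_1,i_2,i_3$ strands to the three boundary sides. The frozen vertices give the frozen webs.

\begin{theorem}\label{thm:known}
Each triangulation gives a quantum seed in the sense of \cite{BZ}, with quantum torus $\bT=\bigoplus_{\bk\in\Z^V}RA^\bk$, variables $A_v=A^{\mathbf e_v}$, and
\[
A^\bk A^{\bk'}=\xi^{\frac12\Pi(\bk,\bk')}A^{\bk+\bk'},\qquad \Pi(\mathbf q_u,\mathbf e_v)=2n\,\delta_{uv}.
\]
Here $\mathbf q_u$ is the column of the exchange matrix at a mutable vertex $u$. Frozen variables are inverted in $\mathscr A(\fS)$ and $\cU(\fS)$.
\begin{enumerate}
\item {\rm\cite{LY}} There is an algebra homomorphism $\tr\colon\rS(\fS)\to\bT$ with $\tr(g_v)\doteq A_v$. It takes the reflection to the bar involution, which fixes every $A^\bk$.
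\item {\rm\cite[Theorems~1.1--1.3]{HW25}} The seeds of different triangulations are mutation equivalent, compatibly with $\tr$. The image of $\tr$ lies in $\cU(\fS)$. It lies in $\mathscr A(\fS)$ if there are at least two punctures.
\item {\rm(\cite{IOS}; see \cite[\S1.4]{CHW} for this formulation.)} If there are at least two punctures, then at $\omega^{1/2}=1$ the image of $\tr$ spans the classical upper cluster algebra over $\C$.
\end{enumerate}
\end{theorem}

\subsection{Directed systems of arcs}

Deleting a set $Z$ of boundary edges from a pb surface $\fS'$ gives a pb surface $\fS'\setminus Z$, in which the punctures at the two ends of a deleted edge are merged.

\begin{lemma}\label{lem:delete}
Suppose that $\fS=\fS'\setminus Z$ has non-empty boundary. Then $\cS(\fS)\to\cS(\fS')$ is injective. Its image consists of the elements which, for every $c\in Z$, have weight zero at $c$ and are killed by all $\partial_{c,h}$.
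\end{lemma}

\begin{proof}
Take a saturated system of $\fS$. For each $c\in Z$ add one arc from $c$ to a boundary edge of $\fS$, inside the complementary region containing $c$, keeping the new arcs disjoint. The result is a saturated system of $\fS'$. So \eqref{eq:sat} identifies $\cS(\fS')$ with $\cS(\fS)\otimes\mathcal O^{\otimes Z}$. The action at $c\in Z$ becomes the regular action on one factor $\mathcal O$, whose highest weight vectors of weight zero are the scalars.
\end{proof}

A saturated system defines a connected graph $\Gamma$, whose vertices are the boundary edges and whose edges are the arcs. The half-edges at each vertex are linearly ordered. Conversely, thickening such a graph recovers the surface with its system. The punctures correspond to the \emph{faces} of $\Gamma$. These are the maximal paths which leave each vertex by the half-edge following the one by which they arrived. Closed faces correspond to interior punctures.

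\begin{definition}
A saturated system $\gamma_1,\dots,\gamma_r$ is \emph{directed} if $\Gamma$ is a simple graph, every vertex is a source or a sink, and the order at every vertex is the order of the labels $1,\dots,r$. It is \emph{short} if every face has at most three edges and no repeated vertex.
\end{definition}

\begin{lemma}\label{lem:directed}
Every pb surface $\fS$ with non-empty boundary, other than the monogon, has the form $\fS'\setminus Z$, where $\fS'$ has a short directed system, no interior punctures and at least four boundary edges.
\end{lemma}

\begin{proof}
Start with the graph of any saturated system of $\fS$ and subdivide every edge into four. The new graph is simple and bipartite. Label the two inner pieces of all old edges first. Each outer piece meets exactly one old vertex, so the outer pieces can be labelled in a way that respects the orders at the old vertices. Order the half-edges at the new vertices by their labels.

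Next, insert a pendant edge between any two consecutive half-edges at a vertex, with a label between theirs. Orient all edges from one part of the bipartition to the other. A face now consists of one non-pendant edge and at most two pendant edges, so the system is short and directed. Neither operation changes the thickened graph. Hence deleting the boundary edges of the new vertices gives back $\fS$.
\end{proof}

From now on, $\fS'$ is a surface as in this lemma. We write $\mathsf E$ for its set of boundary edges, and $\gamma_k$ runs from $a_k\in\mathsf E$ to $b_k\in\mathsf E$.

Let $W_k=W\otimes W$, with the two factors attached to $a_k$ and $b_k$. For $k<l$, let $s_{kl}\in\{0,1\}$ be the number of common vertices of $\gamma_k$ and $\gamma_l$. Let $\check R_{lk}\colon W_l\otimes W_k\to W_k\otimes W_l$ act by $\check R$ on the two factors attached to a common vertex, and by the flip on the others. Write $\mu$ for multiplication. Define $\bM$ to be the $\Z^r$-graded algebra generated by $W_1,\dots,W_r$, subject to the quantum matrix relations on each $W_k$ and to
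\begin{equation}\label{eq:cross}
\mu(z)=t^{-s_{kl}/n}\mu(\check R_{lk}z)\qquad(z\in W_l\otimes W_k,\ k<l).
\end{equation}
This is a matrix version of the graph algebras of \cite{AGS}. Let $\det_k$ be the quantum determinant of $W_k$.

\begin{lemma}\label{lem:M}
Sending generators to stated arcs defines a surjection $\Psi\colon\bM\to\cS(\fS')$, which is injective in each multidegree. The elements $\det_k$ are central, and the $\det_k-1$ generate $\ker\Psi$.
\end{lemma}

\begin{proof}
The map exists by (R3). By \eqref{eq:cross}, ordered multiplication $\mathcal O_t(M_n)^{\otimes r}\to\bM$ is onto. Under \eqref{eq:sat}, its composite with $\Psi$ is the tensor power of the quotient map $\mathcal O_t(M_n)\to\mathcal O$. This quotient map is injective in each degree, since a non-zero multiple of $\det-1$ is never homogeneous. The commutator of $\det_k$ with a generator is homogeneous and is killed by $\Psi$, so it vanishes. The description of the kernel follows.
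\end{proof}

All arcs at a vertex $c$ have the same orientation. We number the $\partial_{c,h}$ accordingly and normalize them by Cartan elements, so that
\begin{equation}\label{eq:partial}
\partial_{c,h}(xy)=x\,\partial_{c,h}(y)+\partial_{c,h}(x)\,\kappa_{c,h}(y).
\end{equation}
Here $\partial_{c,h}$ and the automorphism $\kappa_{c,h}$ act on $W_k$ by $\partial_h$ and $\kappa_h$ in the factor attached to $c$. If there is no such factor, they act by $0$ and $1$.

Put $G=\SL(\C)$. At $\omega^{1/2}=1$, Lemma~\ref{lem:M} gives $\cS(\fS')\otimes_R\C=\C[G^r]$. The group $G^{\mathsf E}$ acts by $X_k\mapsto g_{a_k}X_kg_{b_k}^{-1}$. The $\partial_{c,h}$ become the Chevalley generators of a maximal unipotent subgroup $N_c$ of the factor indexed by $c$.

\subsection{The reduced algebra as a localization}

Let $\fS=\fS'\setminus Z$ be triangulable with non-empty boundary. Restore one deleted edge on each boundary circle which has lost all its edges. This gives a triangulable surface $\fS^\circ$ without interior punctures, with $\fS\subseteq\fS^\circ\subseteq\fS'$. Bad arcs and frozen webs of $\fS$ are also bad arcs and frozen webs of $\fS^\circ$.

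\begin{proposition}\label{prop:clasp}
The map $\cS^+(\fS)\to\rS(\fS)$ is injective, and $\rS(\fS)$ is the Ore localization of $\cS^+(\fS)$ at the frozen webs. If $\fS$ has no interior punctures, then $\tr$ is injective.
\end{proposition}

\begin{proof}
\emph{Generation.} Let $\alpha$ be a stated web with an endpoint $z$ of state $i$ on $c$. Let $p$ be the initial puncture of $c$, and let $c'$ be the edge ending at $p$. Slide $z$ at constant height until it is the endpoint nearest to $p$.

Now replace the end of this strand by an $n$-valent vertex with two bundles. The first has $i-1$ strands and the states $n-i+2,\dots,n$. It ends on $c$, on the side away from $p$, at the height of $z$. The second has $n-i$ strands and the states $i+1,\dots,n$, increasing towards $p$. It goes around $p$ and ends on $c'$ above all other endpoints. Call the new web $\alpha'$.

Push the new vertex onto $c$ by (R1). The first bundle becomes a family of nested trivial arcs. By (R2), their new endpoints must receive the states $1,\dots,i-1$, in a unique order. So the states $i,\dots,n$ are shared between the original strand and $n-i$ corner arcs around $p$. By (C1), the innermost corner arc must have state $n$ on $c$, and it can then be factored out. The next one must have state $n-1$, and so on. Only one term survives, and in it the original strand has state $i$. Thus
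\[
\alpha'\doteq C_n\cdots C_{i+1}\,\alpha\qquad\text{in }\rS(\fS),
\]
where the $C_j$ are diagonal corner arcs.

Doing this for every endpoint of $\alpha$ produces a clasped web. Hence every element of $\rS(\fS)$ lies in the image of $\cS^+(\fS)$ after multiplication by a product of frozen webs. These are invertible, and quasi-commute with all weight vectors, by (C2).

\emph{Injectivity.} By Lemma~\ref{lem:delete}, $\cS^+(\fS)\subseteq\cS^+(\fS^\circ)$. The map $\cS(\fS)\to\rS(\fS^\circ)$ factors through $\rS(\fS)$. So all remaining claims follow once we show, for $\fS=\fS^\circ$, that $\tr$ is injective on $\cS^+(\fS)$.

Put $\hbar=\omega^{1/2}-1$. Being a joint kernel, $\cS^+(\fS)$ is closed under division by $\hbar$ inside the free module $\cS(\fS')$. It is therefore enough to prove injectivity at $\omega^{1/2}=1$. There $\cS^+(\fS)\otimes_R\C$ is a subalgebra of $\C[G^r]^H$, where $H=G^Z\times\prod_{c\notin Z}N_c$.

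The generic stabilizer of $H$ is trivial. Indeed, an element of a stabilizer is determined by its component $u\in N_c$ at one vertex $c\notin Z$. This component fixes the flag of $N_c$, and also the flag of any $N_{c'}$, $c'\notin Z$, transported to $c$ along any path. Since $\fS$ is not a monogon, some such path uses some edge exactly once. So $u$ fixes two generic flags, and $u=1$.

It follows that $\C[G^r]^H$ has transcendence degree at most
\[
(r-|Z|)(n^2-1)-m\tbinom n2,
\]
which is $|V|$ by \eqref{eq:V}. The image of $\cS^+(\fS)\otimes_R\C$ contains the $|V|$ algebraically independent elements $A_v$. A homomorphism between commutative domains which preserves a finite transcendence degree is injective.
\end{proof}

\section{The category of a directed system and its localizations}\label{sec:cat}

\subsection{A Weyl group element}

For each $c\in\mathsf E$ take a chain of type $A_{n-1}$ with nodes $(c,1),\dots,(c,n-1)$. Let $J$ be the disjoint union of these chains. Let $\pi_k$ be the automorphism of $J$ which exchanges $(a_k,h)$ with $(b_k,n-h)$ and fixes the other chains. Put $\sigma_k=\pi_k\cdots\pi_1$ and $\sigma_0=\mathrm{id}$.

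The Dynkin diagram $I$ is obtained from $J$ by adding nodes $e_1,\dots,e_r$, where $e_k$ is joined to
\[
\sigma_{k-1}^{-1}(a_k,n-1)\qquad\text{and}\qquad\sigma_{k-1}^{-1}(b_k,n-1).
\]
These are ends of two different chains. Together with $e_k$, the two chains form a diagram of type $A_{2n-1}$. Let $w_k$ be the element of its Weyl group $S_{2n}$ which exchanges $i$ and $i+n$ for $1\le i\le n$. Put $w=w_1\cdots w_r$.

The element $w_k$ permutes the simple roots indexed by $J$ according to $\sigma_{k-1}^{-1}\pi_k\sigma_{k-1}$. By induction, $w_1\cdots w_k$ permutes them according to $\sigma_k$. The inversions of $w_k$ are the $n^2$ positive roots of its $A_{2n-1}$ which involve $\alpha_{e_k}$. Their images under $w_1\cdots w_{k-1}$ are therefore
\[
\beta^k_{ij}=\delta_k+\sum_{i\le h<n}\alpha_{a_k,h}+\sum_{j\le h<n}\alpha_{b_k,h},\qquad
\delta_k=w_1\cdots w_{k-1}\alpha_{e_k},
\]
for $1\le i,j\le n$. They are positive, since the coefficient of $\alpha_{e_k}$ is $1$. So reduced words for the $w_k$ concatenate to a reduced word for $w$. We use the standard word for $w_k$, which lists the pairs $(i,j)$ in decreasing lexicographic order. Let $S^k_{ij}$ be the modules of Theorem~\ref{thm:PBW}, with classes $y^k_{ij}$.

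By unitriangularity, the $\delta_k$ and the $\alpha_{c,h}$ form a basis of $\mathsf Q$. Define the \emph{multidegree} $\mathbf d\colon\mathsf Q\to\Z^r$ by $\mathbf d(\delta_k)=\mathbf e_k$ and $\mathbf d(\alpha_{c,h})=0$. Invariance of the bilinear form gives
\begin{equation}\label{eq:pair}
(\alpha_{a_k,h},\beta^k_{ij})=\delta_{h,i}-\delta_{h+1,i},\qquad
(\alpha_{b_k,h},\beta^k_{ij})=\delta_{h,j}-\delta_{h+1,j},
\end{equation}
and $\beta^k_{ij}$ is orthogonal to the other chains. Hence for $k<l$ there is an integer $c_{kl}$ with
\begin{equation}\label{eq:ckl}
(\beta^k_{ij},\beta^l_{i'j'})=c_{kl}+\delta_{a_k,a_l}\delta_{i,i'}+\delta_{b_k,b_l}\delta_{j,j'} .
\end{equation}

Let $\Omega$ be the skew-symmetric form on $\mathsf Q$ which factors through $\mathbf d$ and satisfies $2\Omega(\delta_k,\delta_l)=c_{kl}+s_{kl}/n$ for $k<l$. For modules of weights $\beta,\gamma$ put
\[
M\otimes N=t^{\Omega(\beta,\gamma)}M\circ N .
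\]
Since $\Omega$ is bilinear, this is again a monoidal structure on $\mathscr C_w$.

\subsection{Identification with the skein algebra}

\begin{theorem}\label{thm:pres}
There is an isomorphism of $R$-algebras $\bM\cong K(\mathscr C_w,\otimes)$ which takes $v_i\otimes v_j\in W_k$ to $y^k_{ij}$. Under it, $\Psi E^*_{c,h}=\partial_{c,h}\Psi$. In particular
\[
\cS(\fS')\cong K(\mathscr C_w,\otimes)\big/({\textstyle\det_1}-1,\dots,{\textstyle\det_r}-1).
\]
\end{theorem}

\begin{proof}
Identify $W_k$ with the span of the $y^k_{ij}$. This is the whole component of multidegree $\mathbf e_k$. Until the last paragraph, products are taken with respect to $\circ$.

\emph{The operators $E^*_{c,h}$.} They preserve $W_k$, and the weights $\beta^k_{ij}$ are distinct. Comparing weights shows that $E^*_{c,h}y^k_{ij}=0$ unless $(c,h)$ is $(a_k,i)$ or $(b_k,j)$, and that $\varepsilon^*_{c,h}(S^k_{ij})\le1$. Also $\varepsilon_{c,h}(S^k_{ij})=0$, because $\alpha_{c,h}$ has multidegree zero and so is not in the cone defining $\mathscr C_w$. For $i<n$, \eqref{eq:jump} and \eqref{eq:pair} now give $\varepsilon^*_{a_k,i}(S^k_{ij})=1$. Thus $E^*_{a_k,i}S^k_{ij}$ is self-dual simple, and it must be $S^k_{i+1,j}$. The same argument applies at $b_k$.

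So $E^*_{c,h}$ acts on $W_k$ as $\partial_{c,h}$ does. By \eqref{eq:pair}, the rule \eqref{eq:Leibniz} coincides with \eqref{eq:partial}.

\emph{Two different arcs.} Let $k<l$. The generator $y^k_{11}$ is the last one of its block, so no monomial in later generators has multidegree $\mathbf e_k+\mathbf e_l$. Theorem~\ref{thm:PBW}(b) gives
\[
y^l_{ij}\,y^k_{11}=t^{(\beta^k_{11},\beta^l_{ij})}\,y^k_{11}\,y^l_{ij}.
\]
We have $\check R(v_j\otimes v_1)=t^{\delta_{j,1}}v_1\otimes v_j$. So by \eqref{eq:ckl}, the two maps $\mu$ and $t^{c_{kl}}\mu\check R_{lk}$ agree on $W_l\otimes y^k_{11}$. Both maps intertwine $1\otimes\partial_{c,h}+\partial_{c,h}\otimes\kappa_{c,h}$ with $E^*_{c,h}$. By induction on $i+j$, these operators generate every $W_l\otimes y^k_{ij}$ from $W_l\otimes y^k_{11}$. Hence
\begin{equation}\label{eq:crossKLR}
\mu=t^{c_{kl}}\mu\check R_{lk}\qquad\text{on }W_l\otimes W_k .
\end{equation}

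\emph{One arc.} Theorem~\ref{thm:PBW}(b) and a comparison of weights give
\[
y^k_{11}y^k_{12}=t\,y^k_{12}y^k_{11},\qquad y^k_{11}y^k_{21}=t\,y^k_{21}y^k_{11}.
\]
Work over the fraction field of $R$, and let $W_+$ and $W_-$ be the eigenspaces of $\check R$ for $t$ and $-t^{-1}$. Under the $\partial_h$ they are generated by $v_1\otimes v_1$ and by $v_1\otimes v_2-t\,v_2\otimes v_1$, respectively. If we group the factors at $a_k$ and the factors at $b_k$, the space of quantum matrix relations is $(W_+\otimes W_-)\oplus(W_-\otimes W_+)$. So it is generated, under the $\partial_{c,h}$, by the two relations just displayed. The kernel of $\mu$ is stable under these operators. Therefore all quantum matrix relations hold.

Passing from $\circ$ to $\otimes$ leaves these relations unchanged and turns \eqref{eq:crossKLR} into \eqref{eq:cross}. We obtain a homomorphism $\bM\to K(\mathscr C_w,\otimes)$. The ordered monomials span $\bM$, and they map to a basis by Theorem~\ref{thm:PBW}(a). So it is an isomorphism.
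\end{proof}

For $Z\subseteq Y\subseteq\mathsf E$, let $\cB_{Y,Z}\subseteq\mathscr C_w$ consist of the modules which are killed by $E^*_{c,h}$ for $c\in Y$, and whose weights are orthogonal to $\alpha_{c,h}$ for $c\in Z$. By \eqref{eq:Leibniz}, it is a monoidal Serre subcategory.

\begin{proposition}\label{prop:based}
\leavevmode
\begin{enumerate}
\item Each $\det_k$ is the class of a real simple module $D_k\in\cB_{\mathsf E,\mathsf E}$.
\item Every simple module of $\mathscr C_w$ has a unique shift $L$ such that $\Psi[L]$ is reflection-invariant. The distinct elements $\Psi[L]$ form a basis $\bB'$ of $\cS(\fS')$. Two such modules give the same element exactly when they become isomorphic after tensoring with products of the $D_k$.
\item For $Z\neq\mathsf E$ we have $\Psi K(\cB_{Z,Z})=\cS(\fS'\setminus Z)$ and $\Psi K(\cB_{\mathsf E,Z})=\cS^+(\fS'\setminus Z)$.
\end{enumerate}
\end{proposition}

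\begin{proof}
(a) Let $N\ge1$. In the weight of $\det_k^N$, the joint kernel of the $E^*_{c,h}$ has rank one, since the invariants of $\mathcal O$ are the scalars. This kernel is spanned by simple classes. The lexicographically largest monomial in $\det_k^N$ is the diagonal one, and its coefficient is a power of $t$. By Theorem~\ref{thm:PBW}(a), $\det_k^N$ is the class of a simple module.

(b) For $M$ of weight $\beta$ put $\mathbb DM=t^{|\mathbf d(\beta)|-(\beta,\beta)/2}M^*$, where $|\cdot|$ is the sum of the coordinates. Then $\mathbb D$ reverses $\otimes$, inverts $\omega^{1/2}$ and fixes the $S^k_{ij}$. So it induces the reflection, which proves the first claim. Since $\det_k$ is central, Theorem~\ref{thm:KKKO}(a) shows that tensoring with $D_k$ is an injective self-map of the set of $\mathbb D$-invariant simple modules. The other claims now follow from Lemma~\ref{lem:M}.

(c) The algebra $\cS(\fS')$ is graded by $\mathsf Q$ modulo the weights of the $D_k$, and the $\partial_{c,h}$ are homogeneous. A homogeneous element lifts to an element of $\bM$ of a single weight. By Lemma~\ref{lem:M}, it is killed by $\partial_{c,h}$ exactly when the lift is killed by $E^*_{c,h}$. The kernel of $E^*_{c,h}$ is spanned by simple classes, so the claim follows from Lemma~\ref{lem:delete}.
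\end{proof}

\subsection{Braiders and localization}

We now invert objects and trivialize the $D_k$. As in \cite[\S4.3]{HW26}, we first pass to a subcategory with the same simple objects on which the $R$-matrices specialize well.

\begin{proposition}\label{prop:loc}
Let $\cB=\cB_{Y,Z}$, and let $F_1,\dots,F_s\in\cB$ be real simple modules, where $s\ge0$. Suppose that $[F_i]x=t^{\phi_i(\beta)}x[F_i]$ for all $x\in K(\cB)$ of weight $\beta$, with $\phi_i$ additive. Then the Ore localization of $\Psi K(\cB)$ at the $\Psi[F_i]$ has a graded monoidal categorification $\cC$. Its simple objects are the $L\otimes F^{\mathbf c}$, with $L\in\cB$ simple and $\mathbf c\in\Z^s$.
\end{proposition}

\begin{proof}
Let $P$ be one of the $F_i$ or $D_k$, and let $P_z$ be its affinization, which is free over $\C[z]$. The intertwiners of \cite[\S1]{KKK} give homogeneous maps $R_{P_z,X}\colon P_z\circ X\to X\circ P_z$. They are natural in $X$ and satisfy the hexagon identity.

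For simple $X$, let $\nu$ be the order of vanishing of $R_{P_z,X}$ at $z=0$. By the definition of $\Lambda$, the number $\Lambda(P,X)+2\nu$ is additive in the weight $\beta$ of $X$. For $X\in\cB$ the same is true of $\Lambda(P,X)$, by the hypothesis and Theorem~\ref{thm:KKKO}(a). So $\nu=\nu_P(\beta)$ is an additive function of $\beta$.

Let $\cB'\subseteq\cB$ be the full subcategory of modules such that, for each $P$ and each weight component $X$ of weight $\beta$, the map $R_{P_z,X}$ is divisible by $z^{\nu_P(\beta)}$. It contains all simple modules of $\cB$. It is closed under direct sums and subquotients, because $X\mapsto X\circ P_z$ is exact with values in free $\C[z]$-modules. It is closed under $\otimes$ by the hexagon identity. So $\cB'$ is abelian and monoidal, and $K(\cB')=K(\cB)$.

On $\cB'$ the maps $R_P(X)=(z^{-\nu_P(\beta)}R_{P_z,X})|_{z=0}$ are natural and satisfy the hexagon identity. They are isomorphisms for simple $X$ by Theorem~\ref{thm:KKKO}(a), hence for all $X$ by induction on length. The product of any two of the modules $P$ is simple. So the pairs $(P,R_P)$ form a real commuting family of graded braiders.

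The localization $\widetilde\cB$ of \cite[\S2]{KKOP21} is an abelian monoidal category with exact tensor product. It is graded by weight, and it receives an exact monoidal functor from $\cB'$ which makes every $P$ invertible. Every object and every morphism of $\widetilde\cB$ comes from $\cB'$ after tensoring with a product of the $P$. Tensoring with $P$ is exact, faithful and preserves simple modules. So the simple objects of $\widetilde\cB$ are the simple modules times Laurent monomials in the $P$, and $K(\widetilde\cB)$ is the Ore localization of $K(\cB)$. For the same reason, the braiders of the $D_k$ extend to $\widetilde\cB$.

These braiders have degree zero, since $\det_k$ is central. The weights of the $D_k$ are linearly independent. After rescaling the braiders by characters of $\mathsf Q$, we may therefore assume that
\[
R_{D_k}(D_k)=\mathrm{id},\qquad R_{D_l}(D_k)\circ R_{D_k}(D_l)=\mathrm{id}.
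\]
Let $\cC$ have the same objects as $\widetilde\cB$, with
\[
\operatorname{Hom}_\cC(X,X')=\bigoplus_{\mathbf a\in\Z^r}\operatorname{Hom}_{\widetilde\cB}(X,D^{\mathbf a}\otimes X').
\]
It is monoidal by \cite[Appendix~A]{KKK}. As a plain category it is the direct sum of the weight components of $\widetilde\cB$, taken over representatives modulo the weights of the $D_k$. So it is abelian, it has the stated simple objects, and $K(\cC)=K(\widetilde\cB)/([D_k]-1)$. Proposition~\ref{prop:based}(b) identifies this with the required algebra.
\end{proof}

For such a category, let $\bB$ be the basis of $K(\cC)$ formed by the reflection-invariant simple classes. The shifts used to define $\otimes$ and to normalize simple classes are powers of $\xi^{1/2}$. So the structure constants of $\bB$ lie in $\Z_{\ge0}[\xi^{\pm1/2}]$.

Put $\lambda=\Lambda-2\Omega$. This function is additive under tensoring either argument with a module $P$, and it vanishes when an argument is some $D_k$. So it extends to the simple objects of $\cC$. The functor $\cB'\to\cC$ preserves composition series. Consequently Theorem~\ref{thm:KKKO} holds for products in $\bB$, with $\lambda$ in place of $\Lambda$ and with reflection-invariance in place of self-duality. We use it in this form below, and we regard $a\nabla b$ and $a\Delta b$ as elements of $\bB$.

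\section{Monoidal categorification of the skein algebras}\label{sec:main}

\subsection{From one cluster to all clusters}\label{sub:criterion}

In this subsection $\fS$ is triangulable and has no interior punctures. By Proposition~\ref{prop:clasp} we may regard $\rS(\fS)$ as a subalgebra of $\cU=\cU(\fS)\subseteq\bT$. We make the following hypothesis, which is verified in \S\ref{sub:proofs}.
\begin{itemize}
\item[(H)] $\rS(\fS)$ is identified, compatibly with the reflection, with $K(\cC)$ for a category as in Proposition~\ref{prop:loc}. For one triangulation, each $A_v$ is up to sign a real element of $\bB$, and the frozen ones come from invertible objects.
\end{itemize}
By Theorem~\ref{thm:KKKO}(a), every initial cluster monomial is then up to sign a real element of $\bB$. Put $\mathbf 1=\sum_{v\in V}\mathbf e_v$ and $\ell(\bk)=-\Pi(\mathbf 1,\bk)$. The next lemma follows an argument of Kashiwara and Kim \cite{KK}.

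\begin{lemma}\label{lem:lead}
The Laurent expansion of each $b\in\bB$ has a unique exponent $\bg(b)$ at which $\ell$ is maximal. Its coefficient is a unit, and $b\mapsto\bg(b)$ is injective. The same statements hold for the minimum of $\ell$.
\end{lemma}

\begin{proof}
Let $a=\pm A^{\mathbf 1}\in\bB$ and write $b=\sum c_\bk A^\bk$. For large $d$, the product $a^db$ is a combination of the cluster monomials $A^{d\mathbf 1+\bk}$ with coefficients $\doteq c_\bk$. Up to signs, this is its expansion in $\bB$. We have $\lambda(a^d,A^{d\mathbf 1+\bk})=\frac dn\ell(\bk)$. So the claims follow from Theorem~\ref{thm:KKKO}(b), with
\begin{equation}\label{eq:g}
a^d\nabla b=\pm A^{d\mathbf 1+\bg(b)} .
\end{equation}
For the minimum, use the socle.
\end{proof}

\begin{proposition}\label{prop:U}
If $\fS$ has at least two punctures, then $\rS(\fS)=\mathscr A(\fS)=\cU$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:known}(b), it suffices to show that each $u\in\cU$ lies in $\rS(\fS)$. Choose $N$ such that $u$ is supported in the slab $|\ell|\le N$. Let $\bB_N\subseteq\bB$ be the set of elements supported in this slab. Working down from $\ell=N$ to $\ell=-N$, subtract from $u$ finitely many multiples of elements of $\bB_N$, so that the remainder $u'$ contains no monomial $A^{\bg(b)}$ with $b\in\bB_N$.

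Suppose that $u'\ne0$. For $\hbar=\omega^{1/2}-1$ one has $\cU\cap\hbar\bT=\hbar\,\cU$ \cite[proof of Lemma~2.8]{HW26}. So after dividing by a power of $\hbar$, we may assume that the classical limit $\bar u'$ is non-zero. It lies in the classical upper cluster algebra. By Theorem~\ref{thm:known}(c), it is a finite sum $\sum c_b\bar b$ with $c_b\in\C^\times$.

Among these $b$, take one with $\ell(\bg(b))$ maximal. By Lemma~\ref{lem:lead}, $A^{\bg(b)}$ occurs in $\bar u'$. Hence all these $b$ are supported in $\ell\le N$. The same argument with minima shows that they are supported in $\ell\ge-N$. So $b\in\bB_N$, which contradicts the choice of $u'$.
\end{proof}

The next proof is a variant of the mutation argument in \cite[\S7]{KKKO18}.

\begin{proposition}\label{prop:mut}
Suppose that $\fS$ has at least two punctures. Then every cluster monomial is up to sign a real element of $\bB$. All signs become positive after composing the identification in {\rm(H)} with an automorphism $A_v\mapsto\pm A_v$ of $\rS(\fS)$. Each exchange relation then comes from a short exact sequence.
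\end{proposition}

\begin{proof}
Consider any seed whose variables are $\epsilon_va_v$, with signs $\epsilon_v$ and real elements $a_v\in\bB$. Fix a mutable vertex $k$ and put $a=a_k$. Let $x$ be $\epsilon_k$ times the mutated variable. By Proposition~\ref{prop:U}, $x\in K(\cC)$. The exchange relation reads
\[
ax=\epsilon^+\xi^{p_+}u^++\epsilon^-\xi^{p_-}u^-,
\]
where $u^\pm\in\bB$ are monomials in the $a_v$ with $v\ne k$, and $\epsilon^\pm$ are the corresponding products of signs. In the mutated quantum torus, $a$ is a sum of two different monomials. Therefore:
\begin{itemize}
\item[$(*)$] no non-zero $R$-multiple of a monomial of the mutated seed lies in $a\,\cU$.
\end{itemize}

Expand $x$ in $\bB$. By Theorem~\ref{thm:KKKO}(b), the maximum of $\lambda(a,\cdot)$ is the same on the supports of $x$ and of $ax$. Moreover $a\nabla b$ occurs in $ax$ for every $b$ in the support of $x$ which attains it. The same holds for $\lambda(\cdot,a)$ and $a\Delta b$. Since $\Pi(\mathbf q_k,\mathbf e_k)=2n$, the numbers $\lambda(a,u^\pm)=-\lambda(u^\pm,a)$ differ by $2$. So the two maxima add up to $2$.

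If every $b$ in the support of $x$ had $\mathfrak d(a,b)=0$, then $u^+\doteq ab$ for one of them, contrary to $(*)$. So some $b$ has $\lambda(a,b)+\lambda(b,a)\ge2$. It attains both maxima, and $\mathfrak d(a,b)=1$. Hence $ab$ is the class of an object of length two whose factors are shifts of $u^+$ and $u^-$.

Choose a unit $c$ such that $a(x-cb)\in Ru^-$. By $(*)$, $x=cb$. Comparing signs gives $\epsilon^+=\epsilon^-$. Both $x$ and $b$ are reflection-invariant, so $c=\epsilon^+$.

Next, $b$ quasi-commutes with the real elements $u^\pm$. So $u^+b$ and $u^-b$ are simple, and $ab^2$ has length two. If $b^2$ were not simple, it would have a composition factor $b'$ with $ab'\doteq u^+b$, contrary to $(*)$. Hence $b$ is real.

The first claim now follows by induction along mutation sequences. For the initial seed, the equalities $\epsilon^+=\epsilon^-$ say that the character $\epsilon$ of $\Z^V$ is trivial on every $\mathbf q_k$. So $A_v\mapsto\epsilon_vA_v$ multiplies each cluster variable by a sign and preserves $\cU$. After this automorphism the initial signs are positive, and $c=1$ at every mutation. The objects of length two give the exact sequences.
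\end{proof}

\begin{proposition}\label{prop:unique}
Suppose that $\fS$ has at least two punctures. All identifications satisfying {\rm(H)} for which every cluster monomial lies in $\bB$ give the same basis $\bB$.
\end{proposition}

\begin{proof}
We use the uniqueness argument for triangular bases \cite{Qin17}. The quiver has a reddening sequence \cite{GS}, and hence so does the opposite quiver. Since $\ell(\mathbf q_v)=2n>0$, the exponent $\bg$ of a cluster variable is its $g$-vector for one of these two quivers. So there is a seed whose mutable variables have $\bg\equiv-\mathbf e_v$ modulo frozen coordinates.

Given $\bk\in\Z^V$, choose $N\ge1$ with $N\ge k_v$ for all $v$. Let $z$ be the cluster monomial of that seed with $\bg(z)=\bk-N\mathbf 1$. Let $P_\bk$ be $A^{N\mathbf 1}z$, rescaled to have leading term $A^\bk$. It does not depend on $\bB$. By \eqref{eq:g}, the element $b_\bk=A^{N\mathbf 1}\nabla z$ has $\bg(b_\bk)=\bk$. Its leading coefficient is a reflection-invariant power of $\omega^{1/2}$, so it is $1$. Thus $\bB=\{b_\bk\}$. Lemma~\ref{lem:lead} and Theorem~\ref{thm:KKKO}(c) give
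\[
P_\bk\in b_\bk+\sum_{\ell(\bk')<\ell(\bk)}t\Z[t]\,b_{\bk'} .
\]
Inverting this relation, $b_\bk\in P_\bk+\sum_{\ell(\bk')<\ell(\bk)}t\Z[t]\,P_{\bk'}$, with finitely many terms for each value of $\ell$.

Let $b'_\bk$ come from a second identification. If $b_\bk-b'_\bk\neq0$, its Laurent coefficients at the largest value of $\ell$ lie in $t\Z[t]$. They are also invariant under $t\mapsto t^{-1}$, which is impossible.
\end{proof}

\subsection{The initial cluster}

\begin{lemma}\label{lem:initial}
For every triangulation of $\fS'$ and every small vertex $v$, there is a real simple module $L\in\cB_{\mathsf E,\emptyset}$ with $g_v\doteq\Psi[L]$.
\end{lemma}

\begin{proof}
First take a triangulation containing the arcs $\gamma_k$. Each hexagon then lies in the region of a face. This face is a path with $s\le3$ edges and $s+1$ distinct vertices. So $g_v$ can be moved into the thickening of this path, and it belongs to the subalgebra generated by the $s$ arcs of the path. This subalgebra is defined by a condition on multidegrees, so it is spanned by a subset of $\bB'$.

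Let $N\in\{1,2\}$, and let $T_N$ be the set of elements of this subalgebra which lie in $\cS^+(\fS')$ and have the same edge weights as $g_v^N$. By Proposition~\ref{prop:based}, $T_N$ is spanned by a subset of $\bB'$. The weights in question are $N\varpi_{i_1},N\varpi_{i_2},N\varpi_{i_3}$ at three different vertices and zero elsewhere. Here the $\varpi_i$ are the fundamental weights, and $\varpi_0=0$.

At $\omega^{1/2}=1$ the subalgebra is $\C[G^s]=\C[G^{s+1}/G]$. By the Peter--Weyl theorem, the rank of $T_N$ is at most the dimension of the space of $G$-invariants in the tensor product of the irreducible representations with these three highest weights. Since $i_1+i_2+i_3=n$, the group $G$ has a dense orbit on the product of the three Grassmannians, formed by the direct sum decompositions of $\C^n$. So this dimension is at most one.

Thus $g_v^N=c_Nb_N$ with $c_N\in R$ and $b_N\in\bB'$. Applying $\tr$ gives $A_v^N\doteq c_N\tr(b_N)$, so $c_N$ is a unit. Hence $g_v\doteq b_1$ and $b_1^2\doteq b_2$. This proves the lemma for this triangulation, and in particular for the frozen webs.

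Let $F_i$ be modules representing the frozen webs. By (C2), Proposition~\ref{prop:clasp} and the injectivity of $\Psi$ in each multidegree, they satisfy the hypothesis of Proposition~\ref{prop:loc} in $\cB_{\mathsf E,\emptyset}$. We obtain a categorification of $\rS(\fS')$ which satisfies (H). Its basis $\bB$ contains the basis $\bB'\cap\cS^+(\fS')$ of $\cS^+(\fS')$.

Now take any triangulation. By Theorem~\ref{thm:known}(b) and Proposition~\ref{prop:mut}, $g_v$ is a unit times a real element of $\bB$. This element lies in $\cS^+(\fS')$, hence in $\bB'$.
\end{proof}

\subsection{Proofs of the main results}\label{sub:proofs}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Write $\fS=\fS'\setminus Z$ as in Lemma~\ref{lem:directed}. Apply Proposition~\ref{prop:loc} to $\cB_{Z,Z}$ with $s=0$. By Proposition~\ref{prop:based}(c), the result categorifies $\cS(\fS)$.

A triangulation of $\fS^\circ$, viewed as a family of arcs between boundary edges, extends to a triangulation of $\fS'$ which keeps all its hexagons. So Lemma~\ref{lem:initial} applies to all webs $g_v$ of $\fS^\circ$, and in particular to the frozen webs of $\fS$. These lie in $\cS^+(\fS)$, so they are represented by real simple modules $F_i\in\cB_{\mathsf E,Z}$. As before, (C2) and Proposition~\ref{prop:clasp} give the hypothesis of Proposition~\ref{prop:loc}. The Grothendieck ring of the resulting category is the localization of $\cS^+(\fS)$ at the frozen webs. By Proposition~\ref{prop:clasp}, this is $\rS(\fS)$.

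The statement on structure constants was noted after Proposition~\ref{prop:loc}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Here $\fS=\fS^\circ$, so the preceding proof shows that (H) holds. By Lemma~\ref{lem:lead}, the elements of $\bB$ have distinct leading monomials with unit coefficients. They therefore stay linearly independent in $\bT$ after any change of ground ring. This proves (a).

Parts (b) and (c) are Propositions~\ref{prop:U} and~\ref{prop:mut}. Independence of the choices is Proposition~\ref{prop:unique}. A mapping class commutes with the reflection and permutes the seeds of triangulations, so it permutes the cluster monomials. Composing with it gives another identification as in Proposition~\ref{prop:unique}. Hence it preserves $\bB$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
Open one puncture of $\Sigma$ into a boundary circle with one boundary edge, and write the resulting surface as $\fS=\fS'\setminus Z$. The proof of Proposition~\ref{prop:based}(c) shows that $\Psi K(\cB_{\mathsf E,\mathsf E})$ is the algebra of $U_t(\mathfrak{sl}_n)$-invariants in $\cS(\fS)$. Proposition~\ref{prop:loc}, with $s=0$, categorifies it. Over $\C(\omega^{1/2})$ this algebra of invariants is the quantum moduli algebra, which is isomorphic to the skein algebra of $\Sigma$ \cite{LS,BFR}.
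\end{proof}

\end{document}
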